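\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[text={150mm,235mm},centering]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}
\setlist[enumerate]{label={\rm(\roman*)},noitemsep,leftmargin=2.2em}

\theoremstyle{plain}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb C}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bP}{\mathbb P}
\newcommand{\bD}{\mathbb D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\kg}{\mathfrak g}
\newcommand{\db}{\bar\partial}
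\newcommand{\rH}{\overline H{}^1}
\newcommand{\wt}{\widetilde}
\newcommand{\GL}{\mathrm{GL}}

\title[Property (T) and $h$-special varieties]{Property (T) and fundamental groups of $h$-special varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32Q45, 14F35, 22D55}
\keywords{$h$-special varieties, entire curves, property (T), reduced cohomology}

\begin{document}

\begin{abstract}
Cadorel, Deng and Yamanoi conjectured that an $h$-special smooth quasi-projective variety, for instance one with a Zariski dense entire curve, has virtually nilpotent fundamental group. They proved this for the linear quotients of the group. We prove a theorem that needs no linearity. If $X$ is smooth, projective and $h$-special, then $\pi_1(X)$ has a normal subgroup with Kazhdan's property (T) and with virtually abelian quotient. If $X$ is quasi-projective, the same holds for every quotient of $\pi_1(X)$ with finite local monodromy at infinity. In particular, such a quotient is virtually abelian as soon as it is amenable or has the Haagerup property.
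\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Fundamental groups of $h$-special varieties}
Campana \cite{Cam04} predicts that his special varieties are exactly those carrying a Zariski dense entire curve. On the analytic side of this prediction, Cadorel, Deng and Yamanoi \cite{CDY} introduced the \emph{$h$-special} varieties. These are the varieties in which a Zariski dense set of pairs of points can be joined by chains of Zariski closures of entire curves (Definition~\ref{def:h}). They proposed the following statement for both classes.

\begin{conjecture}[\cite{CDY}]\label{conj}
The fundamental group of a smooth complex quasi-projective variety which is special or $h$-special is virtually nilpotent.
\end{conjecture}

Their main theorem \cite[Theorem A]{CDY} gives this conclusion for the image of any representation in $\GL_N(\bC)$. In the projective case it goes back to Campana \cite{Cam04} for special varieties, and to Yamanoi \cite{Yam10} for varieties with a Zariski dense entire curve. Cao, Deng, Hacon and P\u aun \cite{CDHP} then showed that these images are virtually of class at most two; see also \cite{OAIb}. Deng and Yamanoi \cite{DY} treated representations in positive characteristic.

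For special varieties Conjecture~\ref{conj} is now a theorem, due to OpenAI \cite{OAIa} in the compact case and to Jiang and Li \cite{JL} in general. This does not settle the $h$-special case. Whether $h$-special varieties are special is a problem of Green--Griffiths--Lang type, and the Green--Griffiths--Lang conjecture, recently proved for surfaces \cite{Surf}, is open in higher dimensions. All the results on $h$-special varieties quoted above concern linear groups.

Our main result applies to arbitrary groups. Let $\overline X$ be a smooth projective compactification of $X$ with simple normal crossing boundary. A quotient of $\pi_1(X)$ has \emph{finite local monodromy} if the small loops around the boundary components have finite order in it. This is no condition when $X$ is projective.

\begin{thmx}\label{main}
Let $X$ be an $h$-special smooth quasi-projective variety, and let $\Gamma$ be a quotient of $\pi_1(X)$ with finite local monodromy. Then there is an exact sequence
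\[
1\to K\to\Gamma\to\Lambda\to1
\]
in which $K$ has Kazhdan's property {\rm(T)} and $\Lambda$ is virtually abelian. In particular, this holds for $\Gamma=\pi_1(X)$ when $X$ is projective.
\end{thmx}

Recall that a group has the \emph{Haagerup property} if it acts properly by affine isometries on a Hilbert space. Amenable groups have this property, and so do groups acting properly on CAT(0) cube complexes.

\begin{corx}\label{cor}
Let $X$ and $\Gamma$ be as in Theorem~\ref{main}.
\begin{enumerate}
\item If $\Gamma$ has the Haagerup property, then it is virtually abelian. Thus Conjecture~\ref{conj} holds for $h$-special projective varieties whose fundamental group has the Haagerup property.
\item If no finite index subgroup of $\Gamma$ maps onto $\bZ$, then $\Gamma$ has property {\rm(T)}. In particular, every torsion quotient of $\pi_1(X)$ has property {\rm(T)}.
\end{enumerate}
\end{corx}

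The hypothesis on the local monodromy cannot be removed from Theorem~\ref{main}, because the integral Heisenberg group is the fundamental group of an $h$-special surface \cite{CDY}. We do not prove Conjecture~\ref{conj} in full. For projective $X$, what remains is the finiteness of the Kazhdan group $K$. Quotients with infinite local monodromy are not treated here.

\subsection{Holomorphic maps into Hilbert spaces}
The group $K$ will be the kernel of the Albanese map of a finite cover. By Mok \cite{Mok95} and Korevaar--Schoen \cite{KS97}, a compact K\"ahler manifold whose fundamental group fails property (T) carries a holomorphic $1$-form with values in a flat Hilbert bundle. If $K$ fails property (T), this gives forms only on the Albanese fibers, where there need not be any entire curve. Our second result passes from the fibers to the total space. It involves no assumption on entire curves.

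\begin{thmx}\label{main:map}
Let $\alpha:M\to A$ be a surjective morphism with connected fibers from a smooth projective variety to an abelian variety. Put $\Gamma=\pi_1(M)$ and $K=\ker(\Gamma\to\pi_1(A))$. Assume that $K$ is the image of the fundamental group of a general fiber, has finite abelianization, and does not have property {\rm(T)}. Then $\Gamma$ has an irreducible unitary representation $H$ with the following properties.
\begin{enumerate}
\item The reduced cohomology $\rH(K,H)$ contains a non-zero $\Gamma$-invariant class.
\item There are a representation of $\Gamma$ by bounded operators on a Hilbert space $E$, containing $H$ as a closed subrepresentation of finite codimension, and an equivariant holomorphic map $\Phi:\wt M\to E$ whose image spans $E$.
\end{enumerate}
\end{thmx}

Theorem~\ref{main:map} is proved in \S\ref{sec:hodge}. Its starting point is a theorem of the fixed part over the universal cover of $A$ which needs no growth condition. In \S\ref{sec:positivity} we use property (i), together with \cite[Theorem A]{CDY}, to bound from below the order functions attached to equivariant maps into $\bP(H)$. In \S\ref{sec:curves} we use property (ii) and the jets of entire curves, in the manner of Bloch, to construct a map that violates this bound.

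\subsection*{Convention and notation}
\begin{itemize}[noitemsep,leftmargin=1.5em]
\item Varieties are complex and irreducible, and $\wt Z$ is the universal cover of $Z$.
\item A subset \emph{spans} a Hilbert space if its linear span is dense. Inner products are linear in the first variable. Unitary representations are denoted by $\pi$, and $\bP(H)$ is the space of lines in $H$.
\item An \emph{algebraic fiber space} $X\to Y$ is a dominant morphism with connected general fiber $F$. It is \emph{$\pi_1$-exact} if $\pi_1(F)\to\pi_1(X)\to\pi_1(Y)$ is exact.
\end{itemize}

\section{Technical preliminaries}

\subsection{$h$-special varieties}
\begin{dfn}[\cite{CDY}]\label{def:h}
For points $x,x'$ of a quasi-projective variety $X$, write $x\sim x'$ if there are holomorphic maps $f_1,\dots,f_l:\bC\to X$ whose images have Zariski closures $Z_1,\dots,Z_l$ with $x\in Z_1$, $x'\in Z_l$ and $Z_i\cap Z_{i+1}\ne\emptyset$ for $i<l$. The variety $X$ is \emph{$h$-special} if $\{(x,x');\ x\sim x'\}$ is Zariski dense in $X\times X$.
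\end{dfn}

\begin{thm}[\cite{CDY}]\label{thm:CDY}
Let $X$ be an $h$-special smooth quasi-projective variety.
\begin{enumerate}
\item Finite \'etale covers and proper birational modifications of $X$ are $h$-special.
\item The quasi-Albanese morphism of $X$ is an algebraic fiber space. Every algebraic fiber space from $X$ to a semi-abelian variety is $\pi_1$-exact.
\item Every representation $\pi_1(X)\to\GL_N(\bC)$ has virtually nilpotent image.
\end{enumerate}
\end{thm}

\subsection{Unitary representations and harmonic forms}\label{sec:unitary}
We refer to \cite{BHV} for property (T). Let $K$ be a finitely generated group and $H$ a unitary representation of $K$. The reduced cohomology $\rH(K,H)$ is the space of cocycles $K\to H$ modulo pointwise limits of coboundaries. If $K$ is normal in $\Gamma$ and $H$ is a representation of $\Gamma$, then $\Gamma/K$ acts on $\rH(K,H)$ by $(\gamma b)(k)=\pi(\gamma)b(\gamma^{-1}k\gamma)$.

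\begin{thm}[Mok, Korevaar--Schoen, Shalom \cite{Mok95,KS97,Sha00}]\label{thm:Shalom}
A finitely generated group $K$ without property {\rm(T)} has a unitary representation $H$ with $\rH(K,H)\ne0$.
\end{thm}

For a flat unitary Hilbert bundle on a compact K\"ahler manifold $F$, the K\"ahler identities and the elliptic estimates hold as in finite rank, but $d$ and $\db$ need not have closed range (cf. \cite{Mok95}). We use the following consequences.
\begin{itemize}[noitemsep,leftmargin=1.5em]
\item A $d$-closed (resp. $\db$-closed) form is the orthogonal sum of a harmonic form and an $L^2$-limit of $d$-exact (resp. $\db$-exact) forms.
\item Harmonic forms decompose by type, and the harmonic $(p,0)$-forms are the holomorphic ones. For a smooth section $w$ one has $\|\partial w\|_{L^2}=\|\db w\|_{L^2}$.
\item A closed $1$-form is a limit of exact forms if and only if its period cocycle is a limit of coboundaries. Hence $\rH(\pi_1(F),H)$ is the space of harmonic $1$-forms.
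\end{itemize}

\subsection{A projective model}\label{sec:model}
Let $X$ be an $h$-special smooth quasi-projective variety of dimension $n$. Fix an integer $m\geq1$, and let $\Gamma$ be the quotient of $\pi_1(X)$ by the $m$-th powers of the loops around the boundary components of $\overline X$. Every quotient with finite local monodromy is a quotient of such a group, and the conclusion of Theorem~\ref{main} passes to quotients. So it suffices to treat $\Gamma$.

The group $\Gamma$ is the fundamental group of the compact orbifold $\cX\supset X$ obtained by taking $m$-th roots of the boundary components. The following construction is standard (compare \cite{Sim11}). If $X$ is projective, one can take $M=\cX=X$.

\begin{lem}
There are a smooth projective variety $M$ and a surjective morphism $\mu:M\to\cX$, with connected and simply connected general fibers, that induces an isomorphism $\pi_1(M)\simeq\Gamma$.
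\end{lem}
\begin{proof}
Let $L_i$ be the tautological roots on $\cX$, and let $P$ be the projectivization of $(\cO\oplus\bigoplus_iL_i)^{\oplus N}$ with $N\ge n+3$. Its coarse space is projective, and the locus with non-trivial isotropy has codimension at least $N$. A general complete intersection $M$ of dimension $n+2$ avoids this locus. The Lefschetz theorem for smooth quasi-projective varieties \cite{GM} gives $\pi_1(M)=\pi_1(P)=\Gamma$. The general fibers of $\mu$ are complete intersection surfaces in a projective space.
\end{proof}

A finite index subgroup of $\Gamma$ gives finite \'etale covers of $X$, $\cX$ and $M$ with the same properties. Let $\alpha:M\to A$ be the Albanese morphism and put $K=\ker(\Gamma\to\pi_1(A))$.

\begin{lem}\label{lem:setup}
After replacing $\Gamma$ by a normal subgroup of finite index, the following hold for every finite index subgroup $\Gamma'\subset\Gamma$, where $K'=K\cap\Gamma'$.
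\begin{enumerate}
\item The Albanese morphism of the corresponding cover of $M$ is a $\pi_1$-exact algebraic fiber space, and its kernel on fundamental groups is $K'$. In particular, $K'$ is finitely generated.
\item A finite dimensional complex representation of $\Gamma'$ has virtually abelian image, and the image of $K'$ is finite.
\item Every finite index subgroup of $K$ has finite abelianization.
\end{enumerate}
\end{lem}
\begin{proof}
The morphism $\alpha$ contracts the general fibers of $\mu$. It thus induces a rational map $X\to A$, which is a morphism as $X$ is smooth. This map is surjective on $\pi_1$. So the induced homomorphism from the quasi-Albanese variety of $X$ to $A$ is surjective with connected kernel. By Theorem~\ref{thm:CDY}, $X\to A$ is a $\pi_1$-exact algebraic fiber space. For general $a\in A$, a dense Zariski open subset of $\alpha^{-1}(a)$ is a fiber bundle with connected fibers over a dense Zariski open subset of the fiber of $X$. Hence $\alpha$ is a $\pi_1$-exact algebraic fiber space too.

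The same applies to all finite covers, so $b_1(\Gamma')\le 2n$. We replace $\Gamma$ by a normal subgroup of finite index with maximal $b_1$. Then $\Gamma'/K'$ is the maximal torsion-free abelian quotient of $\Gamma'$, and (i) follows.

A compact K\"ahler manifold with surjective Albanese map has only abelian torsion-free nilpotent quotients of its fundamental group \cite[Corollaire 3.1]{Cam95}. With Theorem~\ref{thm:CDY}(iii), this shows that linear images of $\Gamma'$ are virtually abelian. Some finite index subgroup $\Gamma''$ therefore has torsion-free abelian image, and then $K\cap\Gamma''$ has trivial image. This proves (ii).

A finite index subgroup of $K$ contains a finite index subgroup $K_1$ which is normal in $\Gamma$. The group $\Gamma/[K_1,K_1]$ is virtually polycyclic, hence linear by the Auslander--Swan theorem. By (ii), $K_1/[K_1,K_1]$ is finite. This proves (iii).
\end{proof}

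\section{Reduced cohomology of the fiber group}\label{sec:hodge}
In this section we prove Theorem~\ref{main:map} and keep its notation. Let $V=\bC^g$ be the universal cover of $A$, and let $z=(z_1,\dots,z_g):\wt M\to V$ lift $\alpha$. Let $V^\circ\subset V$ be the preimage of the set of regular values of $\alpha$. For $a\in V^\circ$, the fiber $\wt F_a=z^{-1}(a)$ is connected, and $F_a=\wt F_a/K$ is a fiber of $\alpha$. Its dimension $d$ is positive, since $K$ is infinite. We fix a K\"ahler form $\omega$ on $M$.

\subsection{A theorem of the fixed part}
Let $H$ be a unitary representation of $K$ and let $\beta\in\rH(K,H)$. Denote by $\theta_a=\theta_a'+\theta_a''$ the harmonic representative of $\beta$ on $F_a$, where $\theta'_a$ has type $(1,0)$. It is non-zero if $\beta\neq0$, and it becomes exact on $\wt F_a$. We set
\[
\varphi(x,x')=\int_{x'}^x\theta_a\in H,\qquad x,x'\in\wt F_a .
\]
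The computation below is the usual one for variations of Hodge structure of weight one. The point is that the \emph{reciprocal} of the energy is plurisuperharmonic, as is known for extremal length on Teichm\"uller space \cite{Miy17}.

\begin{proposition}\label{prop:fixed}
\begin{enumerate}
\item The norm $\|\theta_a\|_{L^2(F_a)}$ does not depend on $a\in V^\circ$.
\item The reduced cohomology classes of $\theta'_a$ and $\theta''_a$ on $F_a$ are locally constant.
\item The function $\varphi$ is pluriharmonic on the part of $\wt M\times_V\wt M$ over $V^\circ$.
\end{enumerate}
\end{proposition}
\begin{proof}
We may assume $\beta\ne0$. Over a small ball $B\subset V^\circ$ choose a $C^\infty$ trivialization $F\times B$ of the family in which the sets $\{x\}\times B$ are complex submanifolds \cite[Proposition 9.5]{Voi}. Then the space of $(1,0)$-covectors of $F_a$ at $x\in F$ depends holomorphically on $a$. The form $\theta_a$ is obtained by projecting a fixed closed form orthogonally to a fixed closed subspace, for an inner product which is smooth in $a$. By elliptic regularity it is smooth on $F\times B$.

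On $\cH=\rH(\pi_1(F),H)$ consider the Hermitian form
\[
Q(\xi,\xi')=\frac{i}{(d-1)!}\int_F\langle\xi\wedge\xi'\rangle\wedge\omega^{d-1}.
\]
It does not depend on $a$. The subspaces $\cH'_a$ and $\cH''_a$ of holomorphic and antiholomorphic forms are $Q$-orthogonal. The square of the $L^2$-norm is $Q$ on $\cH'_a$ and $-Q$ on $\cH''_a$.

Restrict to a complex line with coordinate $t$, and put $u=[\theta'_a]$, $v=[\theta''_a]$. The form $\partial_{\bar t}\theta'_a$ is closed and of type $(1,0)$, so $u_{\bar t}\in\cH'_a$. Likewise $v_t\in\cH''_a$. Since $u+v$ is constant,
\[
u_t=-v_t\in\cH''_a,\qquad v_{\bar t}=-u_{\bar t}\in\cH'_a .
\]
Put $e=\|\theta_a\|^2=Q(u,u)-Q(v,v)$ and $N=\|u_t\|^2+\|u_{\bar t}\|^2$. Then
\[
e_t=Q(u,u_{\bar t})+Q(u_t,v),\qquad\text{so}\qquad |e_t|^2\le eN .
\]
Differentiating $Q(u_t,u)=0$ in $\bar t$ gives $Q(u_{t\bar t},u)=\|u_t\|^2$. Hence
\[
\partial_{\bar t}\partial_tQ(u,u)=\partial_{\bar t}Q(u,u_{\bar t})=N .
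\]
As $Q(u,u)+Q(v,v)$ is constant, $e_{t\bar t}=2N$. Therefore
\[
(-1/e)_{t\bar t}=e^{-3}\bigl(e\,e_{t\bar t}-2|e_t|^2\bigr)\ge0 .
\]
Thus $-1/e$ is a negative plurisubharmonic function on $V^\circ$. It extends to $V=\bC^g$, so it is constant. This proves (i). It also gives $N=0$, which is (ii).

By (ii), the holomorphic form $\partial_{\bar t}\theta'_a$ has class zero, so it vanishes. A local branch of $\int_{x'}^x\theta'_a$ is therefore holomorphic along the complex submanifolds $\{(x,x')\}\times B$. It is also holomorphic along the fibers, hence it is holomorphic. In the same way $\int_{x'}^x\theta''_a$ is antiholomorphic. This proves (iii).
\end{proof}

We call $\|\beta\|=\|\theta_a\|$ the \emph{Hodge norm}. Suppose that $H$ is a unitary representation of $\Gamma$. An element $\gamma\in\Gamma$ maps $\wt F_a$ isometrically to $\wt F_{\gamma a}$, and carries the harmonic representative of $\beta$ to that of $\gamma\beta$. So Proposition~\ref{prop:fixed}(i) gives
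\begin{equation}\label{eq:isometry}
\|\gamma\beta\|=\|\beta\|\qquad\text{for all }\gamma\in\Gamma,\ \beta\in\rH(K,H).
\end{equation}

\subsection{An invariant class}
\begin{lem}\label{lem:invariant}
There is an irreducible unitary representation $H$ of $\Gamma$ with $\rH(K,H)^\Gamma\ne0$. It satisfies $H^K=0$.
\end{lem}
\begin{proof}
By Theorem~\ref{thm:Shalom} there are a unitary representation $H_0$ of $K$ and a class $\beta_0\in\rH(K,H_0)$ of norm one. Let $H_1\supset H_0$ be the induced representation of $\Gamma$. By \eqref{eq:isometry}, the classes $\gamma\beta_0$ with $\gamma\in\Gamma/K\simeq\bZ^{2g}$ are orthonormal in $\rH(K,H_1)$. Normalized sums over large cubes give unit classes $\beta_n$ with $\langle\gamma\beta_n,\beta_n\rangle\to1$ for every $\gamma$.

Let $\theta_n$ be the harmonic representative of $\beta_n$ on a fixed fiber $F$, and let $b_n:K\to H_1$ be its period cocycle at a fixed base point. The $\theta_n$ are bounded in every $C^k$-norm. They therefore define a harmonic form $\theta$ of norm one with values in a Hilbert ultrapower $H_2$ of $H_1$, with period cocycle $b=(b_n)$.

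A fixed partition of unity represents any cocycle $c$ by a closed form on $F$ which is locally a linear combination of finitely many values of $c$, with fixed smooth coefficients. The $L^2$-product of this form with $\theta_n$ is $\langle[c],\beta_n\rangle$. Taking $c=\gamma b_n$ and passing to the limit, we get $\langle\gamma[b],[b]\rangle=1$. By \eqref{eq:isometry} for $H_2$, both classes have norm one. Hence $\gamma[b]=[b]$.

We may replace $H_2$ by the separable subrepresentation generated by the values of $b$. Let $S$ be a finite generating set of $K$. We change $b$ in its reduced class so that $(b(s))_{s\in S}$ is orthogonal to the coboundaries, that is, $\sum_s(\pi(s)^{-1}-1)b(s)=0$. Write $H_2=\int^\oplus H_y$ as a direct integral of irreducible representations of $\Gamma$, and $b=(b_y)$. For almost every $y$, the cocycle $b_y$ satisfies the same equation, and each $\gamma b_y-b_y$ is a limit of coboundaries. Any such $y$ with $b_y\ne0$ gives the required $H=H_y$.

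The subspace $H^K$ is $\Gamma$-invariant. It is not $H$, because $K$ has finite abelianization. So it is zero.
\end{proof}

\subsection{Extension across the singular fibers}
\begin{lem}\label{lem:arcs}
Let $x,x':\bD\to\wt M$ be holomorphic maps with $z\circ x=z\circ x'=a$ and $a(\bD^*)\subset V^\circ$. Then $\varphi(x(t),x'(t))$ is bounded near $t=0$.
\end{lem}
\begin{proof}
We may shrink $\bD$ and make a ramified base change. In the generic fiber of the family $(F_{a(t)})$, choose a general complete intersection curve of large degree through the two marked points. Semistable reduction gives a proper family $\cC\to\bD$ of connected reduced nodal curves $C_t$, smooth over $\bD^*$ and with smooth total space. It comes with a map to $\wt M/K$ and two sections lifting the marked points. For $t\ne0$, the group $\pi_1(C_t)$ maps onto $K$ by the Lefschetz theorem. Hence the induced $K$-cover of $\cC$ is connected, and so is its central fiber.

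The two lifted sections are thus joined, for all small $t$, through a fixed finite chain of charts on which $H$ is trivialized. Each chart is a product of discs or a neighborhood $\{ww'=t\}$ of a node. It suffices to bound the oscillation of primitives of $\theta'_{a(t)}$ and $\theta''_{a(t)}$ on the fibers of slightly smaller charts. We treat $\theta'$.

The square of the $L^2$-norm of $\theta'_{a(t)}$ on $C_t$ is a cup product. By Proposition~\ref{prop:fixed}(ii) it is independent of $t$. In a product chart the Cauchy estimates then suffice. In a nodal chart, write $\theta'_{a(t)}=\sum_kc_kw^{k-1}dw$ on $|t|<|w|<1$. The coefficient $c_0$ is a period, so it is independent of $t$, again by Proposition~\ref{prop:fixed}(ii). The $L^2$-bound gives $\|c_0\|^2\log(1/|t|)=O(1)$, so $c_0=0$. It also bounds
\[
\sum_{k>0}k^{-1}\bigl(\|c_k\|^2+|t|^{-2k}\|c_{-k}\|^2\bigr).
\]
Hence $\sum_{k\ne0}c_kw^k/k$ is bounded on $2|t|\le|w|\le1/2$, uniformly in $t$.
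\end{proof}

\begin{lem}\label{lem:primitive}
If $H^K=0$, there is a holomorphic map $\Phi_0:\wt M\to H$ with $d\Phi_0|_{\wt F_a}=\theta'_a$ for all $a\in V^\circ$.
\end{lem}
\begin{proof}
\emph{Step 1. Local primitives.} Choose a subvariety of $M$ which is generically finite over $A$, and flatten it. We obtain a smooth projective modification $A'\to A$ and a normal variety $S$, finite over $A'$, with a morphism $S\to M$ over $A$. Let $M'\to M$ be a smooth modification which maps to $A'$, and put $V'=V\times_AA'$.

Cover $V'$ by small balls $B_i$ such that $S\times_{A'}B_i\to M$ lifts to $\wt M$ over $V$, and fix such lifts. For a general $x\in\wt{M'}$ over $B_i$, let $\Phi_i(x)$ be the average of $\varphi(x,s)$ over the lifted points $s$ of $S$ which have the same image in $V'$ as $x$.

By Proposition~\ref{prop:fixed}, $\Phi_i$ is pluriharmonic outside a proper analytic subset. By Lemma~\ref{lem:arcs}, it is bounded on each small disc transverse to this subset. So it extends in codimension one by the Poisson formula, and then everywhere by Hartogs' theorem applied to $\partial\Phi_i$ and $\db\Phi_i$. For the same reason, $g_{ij}=\Phi_i-\Phi_j$ is a pluriharmonic function on $B_i\cap B_j$.

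\emph{Step 2. Gluing.} Let $\mathcal P$ be the sheaf of $H$-valued pluriharmonic functions on $V'$. We have an exact sequence
\[
0\to H\to\cO(H)\oplus\overline{\cO}(H)\to\mathcal P\to0 .
\]
As $V'$ is a smooth modification of $\bC^g$, we have $H^1(V',\cO)=0$. The Dolbeault complex consists of nuclear Fr\'echet spaces, so $H^1(V',\cO(H))=0$ as well. Hence $H^1(V',\mathcal P)$ embeds in $H^2(V',H)=\operatorname{Hom}(H_2(V',\bZ),H)$.

For $k\in K$, the function $\pi(k)\Phi_i(k^{-1}x)$ arises from the same construction with other lifts of $S$. So it differs from $\Phi_i$ by a pluriharmonic function on $B_i$. Thus $(\pi(k)g_{ij})$ and $(g_{ij})$ are cohomologous. The image of $(g_{ij})$ in $H^2(V',H)$ therefore takes values in $H^K=0$, and $(g_{ij})$ is a coboundary.

Correcting the $\Phi_i$, we get a pluriharmonic function on $\wt{M'}$ whose differential on a general fiber is $\theta_a$. As $\wt{M'}$ is simply connected, it is the sum of a holomorphic and an antiholomorphic function. The holomorphic summand descends to $\wt M$ and is the required $\Phi_0$.
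\end{proof}

\subsection{Proof of Theorem~\ref{main:map}}
Take $H$ and a non-zero invariant class $\beta$ as in Lemma~\ref{lem:invariant}. The conjugate representation $\overline H$ also satisfies (i), so we may assume $\theta'_a\ne0$. Take $\Phi_0$ as in Lemma~\ref{lem:primitive}.

The group $\Gamma$ acts on $H$-valued functions on $\wt M$ by $(\gamma u)(x)=\pi(\gamma)u(\gamma^{-1}x)$, and likewise on forms. Since $\beta$ is invariant, $g_\gamma=\gamma\Phi_0-\Phi_0$ is constant on each $\wt F_a$. It is locally bounded on $V$, so it is an entire function of $z$. As $\Gamma$ acts on $V$ by translations, each $\gamma\mapsto\partial g_\gamma/\partial z_j$ is a cocycle. A partition of unity gives smooth maps $u_j:\wt M\to H$ with $\gamma u_j-u_j=\partial g_\gamma/\partial z_j$. The forms
\[
\db u_j\qquad\text{and}\qquad\eta=d\Phi_0-\sum_ju_j\,dz_j
\]
are invariant, so they are $H$-valued forms on $M$.

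Suppose first that $M$ carries a non-zero harmonic $(0,1)$-form with values in $H$. Its conjugate is a closed holomorphic form with values in $\overline H$. If $\Phi_1$ is a primitive, then $\Phi=(\Phi_1,1)$ is equivariant for a representation on $\overline H\oplus\bC$ having $\overline H$ as a subrepresentation. In this case we replace $H$ by $\overline H$.

Otherwise, $\db u_j=\lim_n\db w_{j,n}$ in $L^2$ for smooth sections $w_{j,n}$ on $M$. Since $\|\partial w\|=\|\db w\|$, the forms $dw_{j,n}$ converge in $L^2$. Their limit is $d\psi_j$, where $\psi_j\in W^{1,2}_{\rm loc}(\wt M,H)$ and each $\gamma\psi_j-\psi_j$ is constant. The function $u_j-\psi_j$ is holomorphic. Hence
\[
c=d\Phi_0-\sum_j(u_j-\psi_j)\,dz_j=\eta+\sum_j\psi_j\,dz_j
\]
is a holomorphic form on $\wt M$. Its differential
\[
dc=\lim_n d\Bigl(\eta+\sum_jw_{j,n}\,dz_j\Bigr)
\]
is a holomorphic form on $M$ and a limit of exact forms. So $dc=0$, and we write $c=d\Phi_1$. Each $\gamma c-c$ is a combination of the $dz_j$ with constant coefficients. Thus each $\gamma\Phi_1-\Phi_1$ is an affine function of $z$. It follows that $\Phi=(\Phi_1,z,1)$ is equivariant for a representation on $H\oplus V\oplus\bC$ having $H$ as a subrepresentation. Note that $d\Phi_1|_{\wt F_a}=\theta'_a\neq0$.

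In both cases let $E$ be the span of the image of $\Phi$. It contains a non-zero vector $\Phi(x)-\Phi(x')$ of $H$. By irreducibility it contains $H$. \qed

\section{Equivariant maps to projective Hilbert spaces}\label{sec:positivity}
We return to the situation of \S\ref{sec:model}, with $\Gamma$ as in Lemma~\ref{lem:setup}.

\subsection{Minimal data}\label{sec:minimal}
\begin{dfn}
A \emph{datum} consists of a finite index subgroup $\Gamma'\subset\Gamma$, an irreducible unitary representation $H$ of $\Gamma'$ with $\rH(K\cap\Gamma',H)^{\Gamma'}\ne0$, and a pair $(E,\Phi)$ as in Theorem~\ref{main:map}(ii) for the group $\Gamma'$.
\end{dfn}

We will show that no datum exists. Assume the contrary.

We use the Shafarevich map of Campana and Koll\'ar \cite{Cam94,Kol93}. Given a homomorphism from the fundamental group of a smooth projective variety to any group, this is a rational fibration whose general fiber has finite monodromy. It contracts every subvariety through a very general point whose normalization has finite monodromy.

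Among all data, choose one for which the base $Y$ of the Shafarevich map of $\Gamma'\to\GL(E)$ has the least dimension. We replace $\Gamma$ by $\Gamma'$, and $X,\cX,M$ by their covers. After modifying $M$ and $Y$, we may assume that $Y$ is smooth and projective and that the Shafarevich map is a morphism $M\to Y$. We fix a non-zero class $\beta\in\rH(K,H)^\Gamma$.

\begin{lem}\label{lem:H}
Let $\Gamma'\subset\Gamma$ have finite index, and put $K'=K\cap\Gamma'$.
\begin{enumerate}
\item The commutant of $\pi(\Gamma')$ is finite dimensional, and $H$ has no non-zero finite dimensional $\Gamma'$-invariant subspace.
\item If a bounded operator $T$ on $H$ commutes with $\pi(K')$ and $T\beta=0$ in $\rH(K',H)$, then $T=0$.
\end{enumerate}
\end{lem}
\begin{proof}
If $H$ were finite dimensional, Lemma~\ref{lem:setup}(ii),(iii) would give $H^1(K,H)=0$. So $H$ is irreducible of infinite dimension, and (i) holds for every such unitary representation. In (ii), the harmonic forms $T\theta_a$ vanish for all $a\in V^\circ$. As $\beta$ is invariant, the values of all the $\theta_a$ span a non-zero $\Gamma$-invariant subspace, which is $H$.
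\end{proof}

In particular $\dim Y>0$. A general fiber of $M\to Y$ is compact and has finite monodromy on $E$, so $\Phi$ is constant on each of its lifts to $\wt M$. Since $\Phi$ spans $E$, the fundamental group of the fiber acts trivially on $E$. Thus the flat bundle $E$ and its section $\Phi$ descend to a dense Zariski open set $Y^\circ\subset Y$.

Let $Z$ be a smooth projective variety with a morphism $Z\to M$ such that $Z\to Y$ is surjective. By this descent, the image of $\pi_1(Z)$ in $\GL(E)$ has finite index in that of $\Gamma$, and $\Phi(\wt Z)$ spans $E$.

By a \emph{curve} in $Z$ we mean a holomorphic map $f:\Sigma\to Z$, where $\Sigma$ is a connected Riemann surface with a proper finite map $p:\Sigma\to\bC$. For a $(1,1)$-form $\vartheta$ put
\[
T(r,f,\vartheta)=\frac1{\deg p}\int_1^r\frac{ds}s\int_{|p|<s}f^*\vartheta .
\]
Suppose that $\vartheta$ is the curvature of a Hermitian line bundle having a section which does not vanish identically on $f$. Then the first main theorem gives $T(r,f,\vartheta)\ge-O(1)$ (cf. \cite{NW}). A curve not contained in a suitable proper Zariski closed subset lifts through a given generically finite surjective morphism, after replacing $\Sigma$ by a finite ramified cover.

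Let $\omega_Y$ be a positive curvature form of an ample line bundle on $Y$. We use the same letter for its pull-backs. The aim of this section is the following inequality.

\begin{proposition}\label{prop:height}
Let $Z$ be as above, and let $\Psi:\wt Z\to\bP(H)$ be a $\pi_1(Z)$-equivariant holomorphic map. Let $\Theta$ be the form on $Z$ induced by the Fubini--Study form. Then there are $C>0$ and a proper Zariski closed subset of $Z$ such that
\[
T(r,f,\omega_Y)\le C\,T(r,f,\Theta)+O(1)
\]
for every curve $f$ in $Z$ not contained in this subset.
\end{proposition}

The level sets of $\Psi$ form a transversely K\"ahler foliation. As in Molino's theory \cite{Mol88}, non-closed leaves produce Killing fields. As in Calabi's rigidity theorem \cite{Cal53}, these extend to $H$. We will use the class $\beta$ to control them.

\subsection{Killing fields}
Let $H'\subset H$ be the span of the image of $\Psi$. Let $q$ be the generic rank of $\Psi$; by Lemma~\ref{lem:H}(i), $q\ge1$. Let $Z^\circ\subset Z$ be the Zariski open set where the rank is $q$. Denote by $\widehat Z$ the complement of the zero section in $\Psi^*\cO(-1)$ over the preimage of $Z^\circ$ in $\wt Z$. It is connected, and the tautological map $\psi:\widehat Z\to H'$ has constant rank $q+1$. The image under $\psi$ of any non-empty open set spans $H'$.

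Let $\kg$ be the real vector space of holomorphic maps $v:\widehat Z\to H'$ such that
\begin{equation}\label{eq:killing}
v(x)\in\operatorname{Im}d\psi_x,\qquad\langle v(x),\psi(x')\rangle+\langle\psi(x),v(x')\rangle=0\qquad\text{for all }x,x' .
\end{equation}
The elements of $\bR\,i\psi\subset\kg$ will be called \emph{scalar}. By \eqref{eq:killing}, $\psi(x)\mapsto v(x)$ is a well defined skew-symmetric operator on the linear span of $\psi(\widehat Z)$. It is tangent to each local image $\cC$ of $\psi$, which is a finite dimensional submanifold of $H'$. So $v$ is a Killing field on $\cC$, and $\kg$ is finite dimensional.

The local flow of $v$ preserves the inner products of points of $\cC$. It therefore extends to a one-parameter unitary group $\exp(tv)$ on $H'$. This group does not depend on $\cC$, and $v\mapsto\exp(v)$ is strongly continuous. The group $\pi_1(Z)$ acts linearly on $\kg$, with
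\begin{equation}\label{eq:conj}
\exp(\gamma\cdot v)=\pi(\gamma)\exp(v)\pi(\gamma)^{-1}.
\end{equation}

Every solution of \eqref{eq:killing} on a connected open set $U\subset\widehat Z$ extends to an element of $\kg$. Indeed, the map $j$ sending $\xi\in H'$ to the function $\langle\xi,\psi(\cdot)\rangle$ on $U$ is injective. The condition $-\langle\psi(x),v(\cdot)\rangle\in j(\operatorname{Im}d\psi_x)$ is expressed by the vanishing of minors that are holomorphic in $x$. It holds on $U$, hence on $\widehat Z$. This defines $v(x)$ for all $x$, and \eqref{eq:killing} follows by analytic continuation.

\begin{lem}\label{lem:leaves}
If every element of $\kg$ is scalar, then the foliation $\ker d\Psi$ is given by the fibers of a dominant rational map $Z\dashrightarrow B$ with connected general fibers.
\end{lem}
\begin{proof}
Let $\tau\subset Z^\circ$ be a small transversal, lifted to $\wt Z$, which $\Psi$ embeds. Let $\cC\subset H'$ be the punctured cone over $\Psi(\tau)$. We first show that a leaf meets each compact subset of $\tau$ in a finite set.

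Suppose that a leaf contains distinct points $y_i\to y$ of $\tau$. A path in the leaf from $y_1$ to $y_i$ gives $\gamma_i\in\pi_1(Z)$ such that $\pi(\gamma_i)$ maps the germ of $\Psi(\tau)$ at $\Psi(y_1)$ to its germ at $\Psi(y_i)$. Choose a unit vector $x_1\in\Psi(y_1)$ and put $x_i=\pi(\gamma_i)x_1$. Passing to a subsequence, we may assume that $x_i\to x\in\cC$, and that the isometries $\pi(\gamma_i):T_{x_1}\cC\to T_{x_i}\cC$ converge.

The unitary operator $u_i=\pi(\gamma_{i+1}\gamma_i^{-1})$ is not scalar, and it maps the germ $(\cC,x_i)$ to $(\cC,x_{i+1})$. It commutes with the exponential maps of the real analytic metric of $\cC$. By analytic continuation along geodesics, the $u_i$ map a fixed neighborhood of $x$ in $\cC$ into $\cC$, and they converge there to the identity. Multiplying $u_i$ by unit scalars tending to $1$, we arrange that $\langle u_ix,x\rangle>0$.

Let $\varepsilon_i>0$ be the distance between the $1$-jets of $u_i|_{\cC}$ and of the identity at $x$. A local isometry is determined by its $1$-jet through the exponential maps. So the holomorphic maps $(u_i-\mathrm{id})/\varepsilon_i$ are uniformly bounded near $x$, in a chart of $\cC$. A subsequence converges to a non-zero vector field $v$. It satisfies \eqref{eq:killing}, and $\operatorname{Im}\langle v(x),x\rangle=0$. It thus gives a non-scalar element of $\kg$, a contradiction.

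The leaves are therefore closed in $Z^\circ$. Let $\tau_0\Subset\tau$ be a smaller transversal, let $L_y$ be the leaf through $y$, and put $n(y)=\#(L_y\cap\tau_0)<\infty$. The transverse measure $\Theta^q$ is invariant under holonomy. For a K\"ahler form $\omega_Z$, Fubini's theorem gives
\[
\int_{\tau_0}\frac1{n(y)}\Bigl(\int_{L_y}\omega_Z^{\dim Z-q}\Bigr)\Theta^q(y)\le\int_Z\Theta^q\wedge\omega_Z^{\dim Z-q}<\infty .
\]
So almost every $L_y$ has finite volume. By Bishop's extension theorem \cite{Bis64}, its closure is analytic, hence algebraic. The subvarieties of this dimension tangent to the foliation form countably many algebraic families. One of these families must cover $Z$, and it defines the required map.
\end{proof}

Let $\Gamma'\subset\Gamma$ be the preimage of the image of $\pi_1(Z)$ in $\GL(E)$, and put $K'=K\cap\Gamma'$. By \eqref{eq:conj}, $\Gamma'$ acts on $\kg$. We replace $Z$ by a finite \'etale cover, which changes neither $H'$ nor $\kg$. By Lemma~\ref{lem:setup}(ii), we can thereby arrange that the image of $\Gamma'$ in $\GL(\kg_\bC)$ is abelian and torsion-free, with connected Zariski closure. Then $K'$ acts trivially on $\kg$, so every $\exp(v)$ commutes with $\pi(K')$.

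\begin{lem}\label{lem:killing}
If $\kg$ has a non-scalar element, then it has a non-scalar $\Gamma'$-invariant element.
\end{lem}
\begin{proof}
Let $\beta'\in\rH(K',H')$ be the projection of $\beta$. It is $\Gamma'$-invariant. By Lemma~\ref{lem:setup}(i) and \eqref{eq:isometry}, the space $\rH(K',H')$ has a $\Gamma'$-invariant Hodge norm.

\emph{Step 1. The orbits of $\Gamma'$ in $\kg$ are bounded.} This is Mautner's argument. Fix a norm on $\kg$. If the claim fails, there are $v$ and $\gamma_n$ with $\lambda_n=|\gamma_n\cdot v|\to\infty$ and $w_n=\gamma_n\cdot v/\lambda_n\to w\ne0$. For $t\in\bR$, \eqref{eq:conj} gives
\[
\|\exp(tw_n)\beta'-\beta'\|=\|\exp(tv/\lambda_n)\beta'-\beta'\|\longrightarrow0 .
\]
Hence $\exp(tw)\beta'=\beta'$. By Lemma~\ref{lem:H}(ii), $\exp(tw)=1$ for all $t$, which is absurd.

So $\kg_\bC$ is a sum of weight spaces for unitary characters of $\Gamma'$. The non-trivial ones have infinite order, by the connectedness of the Zariski closure. Assume that all invariant elements are scalar. Then there is a weight vector $v_1+iv_2\ne0$, with $v_1,v_2\in\kg$, whose character $\chi$ has infinite order. We derive a contradiction.

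\emph{Step 2. A normal operator.} The operator $v_1+iv_2$ has the formal adjoint $-v_1+iv_2$. So it has a closure $R$, and $\pi(\gamma)R\pi(\gamma)^{-1}=\chi(\gamma)R$. The spectral projections of $R^*R$ commute with $\pi(\Gamma')$. By Lemma~\ref{lem:H}(i), $R^*R$ has finite spectrum, and so $R$ is bounded. The commutator $[R,R^*]=2i[v_1,v_2]$ is an invariant element of $\kg_\bC$, hence scalar. A scalar commutator of bounded operators is zero. Thus $R$ is normal, and its spectrum lies on finitely many circles centered at $0$.

\emph{Step 3. The operator $R$ has a non-zero eigenvalue.} For a unit vector $x$ put $\nu(x)=\langle Rx,x\rangle$ and $h=|\nu|^2$. Then $h$ is a $\Gamma'$-invariant smooth function on $\bP(H')$ with bounded Hessian. Its gradient is a constant multiple of the component of $(\bar\nu R+\nu R^*)x$ orthogonal to $x$. At a point of $Z^\circ$ this gradient is tangent to the image of $\Psi$.

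Regard $h$ as a function on $Z$, and let $h_0$ be its maximum. If $h_0=0$, polarization gives $\langle R\psi(x),\psi(x')\rangle=0$ for all $x,x'$, so $R=0$. Thus $h_0>0$.

Suppose that the gradient on $\bP(H')$ is non-zero at every maximum point. Put $\Omega=\Theta^{q-1}\wedge\omega_Z^{\dim Z-q}$. Since $Z$ is compact, there are $c,C>0$ such that for all $s<h_0$ close to $h_0$,
\begin{align*}
c\int_{h>s}\Theta\wedge\Omega&\le\int_{h>s}i\partial h\wedge\db h\wedge\Omega\\
&=-\int_{h>s}(h-s)\,i\partial\db h\wedge\Omega\le C(h_0-s)\int_{h>s}\Theta\wedge\Omega .
\end{align*}
The last integral is positive, so this is impossible as $s\to h_0$.

Hence there is a unit vector $x$ with $\nu=\nu(x)\neq0$ and $(\bar\nu R+\nu R^*)x=2|\nu|^2x$. Its spectral measure for $R$ is supported on the line $\operatorname{Re}(\bar\nu\lambda)=|\nu|^2$. This line avoids $0$ and meets the spectrum in a finite set. So $R$ has an eigenvalue $\lambda\ne0$.

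\emph{Step 4.} Let $P$ be the projection onto the $\lambda$-eigenspace. It commutes with $\pi(K')$. As $\chi$ has infinite order, $P$ has infinitely many mutually orthogonal conjugates $P_\gamma=\pi(\gamma)P\pi(\gamma)^{-1}$. The classes $P_\gamma\beta'=\gamma(P\beta')$ are orthogonal components of $\beta'$, and they all have the same norm. Hence $P\beta'=0$. This contradicts Lemma~\ref{lem:H}(ii).
\end{proof}

\subsection{Algebraic leaves}
The minimality of the datum is used only in the next lemma.

\begin{lem}\label{lem:descent}
Let $Z\to B$ be a surjective morphism with connected fibers such that $\Psi$ is constant on the lifts of a general fiber $G$. Then the image of $G$ in $Y$ is a point.
\end{lem}
\begin{proof}
The image $N$ of $\pi_1(G)$ is a finitely generated normal subgroup of $\pi_1(Z)$. It preserves every line $\Psi(x)$. Eigenvectors of a unitary operator with different eigenvalues are orthogonal, and $\wt Z$ is connected. So $N$ acts by scalars on $H'$.

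Let $H_1\subset H'$ be an irreducible $\Gamma'$-subrepresentation. Let $E_1$ be the quotient of $E$ by the orthogonal complement of $H_1$ in $H$, and let $\Phi_1:\wt M\to E_1$ be the induced map.

Choose a finite dimensional complement $U$ of $H_1$ in $E_1$. There is a finite dimensional subspace $H_2\subset H_1$ such that a finite symmetric generating set of $N$ maps $U$ into $U\oplus H_2$. Since $N$ is scalar on $H_1$, we get a decomposition of $N$-modules
\[
E_1=(U\oplus H_2)\oplus(H_1\cap H_2^\perp).
\]
On a general fiber, the second component of $\Phi_1$ is a holomorphic section of a flat unitary bundle over a compact manifold. It is therefore parallel, and its value is fixed by $N$. So $(n-1)\Phi_1(x)\in U\oplus H_2$ for all $n\in N$ and $x\in\wt Z$. As $\Phi_1(\wt Z)$ spans $E_1$, the space $S=\sum_{n\in N}(n-1)E_1$ is finite dimensional. It is $\Gamma'$-invariant, so $S\cap H_1=0$.

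The class $\beta$ has a non-zero projection to $\rH(K',H_1)$ by Lemma~\ref{lem:H}(ii). Thus $\Gamma'$, $H_1$ and $E_1/S$, with an equivalent Hilbert norm and the map induced by $\Phi$, form a datum. The group $N$ acts trivially on $E_1/S$.

Let $M'$ be the cover of $M$ given by $\Gamma'$. The flat bundle $E_1/S$ descends to a finite \'etale cover $Y'$ of $Y^\circ$, over which $M'$ has connected fibers. It has finite monodromy on the normalization of the image of $G$ in $Y'$. The same then holds on the preimage of this image in $M'$. If the image of $G$ had positive dimension, these preimages would pass through very general points of $M'$ and have dimension greater than $\dim M-\dim Y$. The new datum would have a Shafarevich base of smaller dimension, contrary to our choice.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:height}}
We may replace $Z$ by finite \'etale covers and by modifications. We argue by induction on the rank $q$, recalling that $q=0$ does not occur.

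Suppose that $\kg$ has a non-scalar element. By Lemma~\ref{lem:killing}, it has a non-scalar invariant element $v$. The group $\exp(tv)$ lies in the finite dimensional commutant of $\pi(\Gamma')$. Let $P$ be the projection onto one of its eigenspaces. After a modification of $Z$, the map $\Psi'=[P\psi]$ is holomorphic and equivariant. It is constant along the flow of $v$, which is non-trivial on the image of $\Psi$. So its rank is less than $q$. The projection $P$ gives a non-zero section of a line bundle with curvature $\Theta-\Theta'$, where $\Theta'$ is the form attached to $\Psi'$. Hence $T(r,f,\Theta')\le T(r,f,\Theta)+O(1)$ for $f$ not contained in its zero set. We conclude by induction.

Suppose now that all elements of $\kg$ are scalar. By Lemmas~\ref{lem:leaves} and \ref{lem:descent}, we may assume that $Z\to Y$ factors through a fibration $Z\to B$ with $\dim B=q$, whose general fibers are the closures of the leaves. Over a dense Zariski open subset of $B$, the form $\Theta$ is a pull-back from $B$.

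Let $Z_1\subset Z$ be a general complete intersection of dimension $q$. The line bundle on $Z_1$ induced by $\Psi^*\cO(1)$ is nef, and $\int_{Z_1}\Theta^q>0$. So it is big. For a large integer $C$, the form $C\Theta-\omega_Y$ is then the curvature of a line bundle on $Z_1$ with a non-zero section.

If $f$ is not contained in a suitable proper Zariski closed subset, its image in $B$ lifts to a curve $f_1$ in $Z_1$ on which this section is not identically zero. The curves $f$ and $f_1$ have the same order functions for $\Theta$ and for $\omega_Y$. The first main theorem for $f_1$ gives the inequality. \qed

\section{Entire curves and the proof of Theorem~\ref{main}}\label{sec:curves}
We keep the minimal datum of \S\ref{sec:minimal}. The morphism $\mu$ is proper with connected fibers, so $\Phi$ descends to a holomorphic section of the flat bundle $E$ on $\cX$. The general fibers of $\mu$ are contracted in $Y$, so there is an induced rational map $X\dashrightarrow Y$. We resolve it by a smooth proper modification $X^\sharp\to X$ and obtain a morphism $g:X^\sharp\to Y$. Modifying $M$, we may assume that $\mu^{-1}(X)$ maps to $X^\sharp$.

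For an entire curve $f:\bC\to X^\sharp$, the flat bundle $f^*E$ is trivial. So $\Phi$ gives an entire function $\Phi_f:\bC\to E$, well defined up to the action of $\Gamma$. We write $T_f(r)=T(r,g\circ f,\omega_Y)$.

\subsection{Growth along entire curves}
Let $Y_1\subset M$ be a general complete intersection of dimension $\dim Y$, and take for $\omega$ a positive curvature form of an ample line bundle on $M$. The pull-back of $\omega_Y$ to $Y_1$ is big. So for a large integer $C$, the form $C\omega_Y-\omega$ is the curvature of a line bundle on $Y_1$ with a non-zero section. We shrink $Y^\circ$ so that, over $Y^\circ$, this section has no zero and $Y_1\to Y$ is finite \'etale.

Let $\mathcal E$ be the set of entire curves $f:\bC\to X^\sharp$ with $g(f(0))\in Y^\circ$ and $r^{10}=O(T_f(r))$.

\begin{lem}\label{lem:dense}
For every proper Zariski closed subset $Y_0\subset Y$, some $f\in\mathcal E$ satisfies $g(f(\bC))\not\subset Y_0$.
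\end{lem}
\begin{proof}
We may assume $Y_0\supset Y\setminus Y^\circ$. The variety $X^\sharp$ is $h$-special by Theorem~\ref{thm:CDY}(i), and $\dim Y>0$. So there are $x\sim x'$ with $g(x)\notin Y_0$ and $g(x)\ne g(x')$. In a chain from $x$ to $x'$, let $f$ be the first map such that $g\circ f$ is non-constant. The Zariski closure of $g(f(\bC))$ contains $g(x)$, so it is not contained in $Y_0$.

The curve $g(f(e^t))$ is periodic and non-constant, so its order function grows at least linearly. For general $t_0$, the curve $t\mapsto f(\exp((t+t_0)^{10}))$ therefore belongs to $\mathcal E$.
\end{proof}

The order function of $f$ in $X^\sharp$ may be much larger than $T_f$. For this reason the next estimate is carried out on $Y_1$.

\begin{lem}\label{lem:growth}
For $f\in\mathcal E$ there is a sequence $r\to\infty$ along which, for each $j\geq0$,
\[
\max_{|t|\le r}\log^+\|\Phi_f^{(j)}(t)\|=o(T_f(r)).
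\]
\end{lem}
\begin{proof}
Lift $g\circ f$ to a curve $f_1:\Sigma\to Y_1$, with $\Sigma\to\bC$ unramified over $0$. The first main theorem gives $T(r,f_1,\omega)=O(T_f(r))$. Put $T=T_f(r)$ and $\delta=T^{-1/10}$. By Borel's lemma, $T_f(r+3\delta)\le2T$ outside a set of finite measure. For such $r$, the area of $f_1$ over the disc $|t|<r+2\delta$ is $O(rT/\delta)$.

Fix a point of $\Sigma$ over $0$. Almost every radius of the disc lifts to a path in $\Sigma$ starting at this point. Let $\ell(\theta)$ be the length of the image under $f_1$ of the lifted radius of argument $\theta$. By the Cauchy--Schwarz inequality,
\[
\int_0^{2\pi}\ell(\theta)\,d\theta=O\bigl((rT\delta^{-1}\log r)^{1/2}\bigr)=O(rT^{11/20}).
\]

Since $\Phi$ descends to $Y^\circ$, the function $\Phi_f$ agrees near $0$ with a branch of $\Phi\circ f_1$. By analytic continuation this persists along the lifted radii. The generators of $\Gamma$ act on $E$ by bounded operators, so $\log^+\|\Phi\|$ grows at most linearly with the distance in $\wt M$. Hence the mean of $\log^+\|\Phi_f\|$ on $|t|=r+2\delta$ is $O(rT^{11/20})$.

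This function is subharmonic, so it is $O(r^2T^{13/20})$ on $|t|\le r+\delta$. As $r=O(T^{1/10})$, this is $O(T^{17/20})$. The Cauchy estimates give the same bound for the derivatives on $|t|\le r$.
\end{proof}

\subsection{A map with small order function}
\begin{proposition}\label{prop:small}
There are $Z$ and $\Psi$ as in Proposition~\ref{prop:height} with the following property. For every proper Zariski closed subset of $Z$, there is a curve $f'$ not contained in it such that $T(r,f',\omega_Y)\to\infty$ and
\[
\liminf_{r\to\infty}\frac{T(r,f',\Theta)}{T(r,f',\omega_Y)}=0 .
\]
\end{proposition}
\begin{proof}
\emph{Step 1. The space of jets.} By Lemma~\ref{lem:dense}, there is an ultrafilter on $\mathcal E$ containing the sets $\{f;\ g(f(\bC))\not\subset Y_0\}$ for all proper Zariski closed $Y_0\subset Y$. The words ``almost all'' refer to this ultrafilter.

Put $e=\dim E/H$, and let $J_eX^\sharp$ be the variety of $e$-jets of parametrized curves. By noetherianity there is a smallest Zariski closed subset $Z'\subset J_eX^\sharp$ which contains the jet lift $j_ef$ for almost all $f$. It is irreducible and dominates $Y$. Given a proper closed subset of $Z'$, almost no $j_ef$ is contained in it.

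Take a multisection of $Z'\times_{X^\sharp}\mu^{-1}(X)\to Z'$, compactify it and resolve. We get a smooth projective variety $Z$ with a morphism to $M$ and a generically finite dominant rational map to $Z'$. Almost all $j_ef$ lift to curves $f'$ in $Z$, and $T(r,f',\omega_Y)=T_f(r)$.

Differentiating $\Phi$ along jets gives meromorphic sections $\sigma_0,\dots,\sigma_e$ of the flat bundle $E$ on $Z$, such that $\sigma_j$ restricts to $\Phi_f^{(j)}$ along $f'$. They are meromorphic at every point of $Z$. Indeed, $Z\to\cX$ lifts locally to an orbifold chart. There $\Phi$ is holomorphic, and the coordinates of the jet in this chart are meromorphic functions on $Z$.

Let $l\le e$ be the first index such that $\sigma_l$ is a combination of $\sigma_0,\dots,\sigma_{l-1}$ modulo $H$, with meromorphic coefficients $c_j$. Then
\[
W=\sigma_l-\sum_{j<l}c_j\sigma_j
\]
is a meromorphic section of $H$ on $Z$.

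\emph{Step 2. The case $W\not\equiv0$.} After a modification of $Z$, the map $\Psi=[W]$ is holomorphic. For almost all $f$, the restriction $W_f$ of $W$ to $f'$ is defined and non-zero, and $\Phi_f,\dots,\Phi_f^{(l-1)}$ are generically independent modulo $H$. Let $D$ be a non-zero $l\times l$ minor of their images in $E/H$, with $D=1$ if $l=0$. By Cramer's rule, $DW_f$ is an entire function which is multilinear in $\Phi_f,\dots,\Phi_f^{(l)}$. Jensen's formula gives
\[
T(r,f',\Theta)\le\frac1{2\pi}\int_0^{2\pi}\log\|DW_f(re^{i\theta})\|\,d\theta+O(1).
\]
We conclude by Lemma~\ref{lem:growth}.

\emph{Step 3. The case $W\equiv0$.} Then $l\ge1$, since $\Phi(\wt Z)$ spans $E$. Let $S_0\subset E$ be the meromorphic subbundle spanned by $\sigma_0,\dots,\sigma_{l-1}$. The relation $W=0$ says that $S_0$ is a constant subspace along almost every $f'$.

Let $S_{j+1}$ be spanned by the local sections of $S_j$ and their derivatives for the flat connection, in all directions of $Z$. These are meromorphic subbundles of finite rank. On a dense Zariski open set, $S_0$ is locally the pull-back of a family of subspaces under a submersion whose fibers are the level sets of $S_0$. Each $S_j$ is pulled back under the same submersion. So each $S_j$ is constant along almost every $f'$.

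If $S_{j+1}=S_j$ for some $j$, then $S_j$ would be a fixed finite dimensional subspace containing $\Phi(\wt Z)$. This is impossible. So some $S_j$ has rank greater than $e$, and $S=S_j\cap H$ is non-zero.

After a modification of $Z$, we may assume that $S$ is a holomorphic subbundle of $H$. The variety $\bP(S)$ is smooth and projective, and its universal cover has a tautological equivariant map $\Psi$ to $\bP(H)$. Along almost every $f'$ the subspace $S$ is constant. Each line in it gives a lift of $f'$ to $\bP(S)$ on which $\Theta$ vanishes. No proper Zariski closed subset of $\bP(S)$ contains all these lifts. Thus $\bP(S)$ has the required property.
\end{proof}

\subsection{End of the proofs}
\begin{proof}[Proof of Theorem~\ref{main}]
Let $\Gamma$ and $K$ be as in Lemma~\ref{lem:setup}. If $K$ did not have property (T), Theorem~\ref{main:map} would give a datum. Propositions~\ref{prop:height} and \ref{prop:small} would then contradict each other. So $K$ has property (T).

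The group $K$ is the kernel of the maximal torsion-free abelian quotient of a normal subgroup of finite index in the original group of \S\ref{sec:model}. It is thus normal in that group, with virtually abelian quotient. The conclusion passes to quotients, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
A group with property (T) fixes a point in every affine isometric action on a Hilbert space \cite{BHV}. So in (i) the group $K$ is finite. A finitely generated group which is virtually abelian modulo a finite normal subgroup is virtually abelian.

In (ii) the group $\Lambda$ is finite, so $K$ has finite index in $\Gamma$, and $\Gamma$ has property (T). Finally, a torsion quotient of $\pi_1(X)$ has finite local monodromy, and none of its subgroups maps onto $\bZ$.
\end{proof}

\end{document}
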